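# Removing zeros of closed 1-forms in finite coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which zeros of a closed 1-form can be removed in a finite covering when the fundamental group is virtually RFRS. We prove that a product of two closed odd-dimensional hyperbolic manifolds with such groups has a finite covering which fibers over the circle. More generally, for $M$ of dimension at least 3 with virtually special fundamental group, $M\times M$ virtually fibers if and only if the $L^2$-Betti numbers of $M$ vanish over every field. For a single manifold we show, under a finite presentability assumption, that Novikov type inequalities built from these numbers are exact in large coverings up to an additive constant. An example shows that the constant cannot be omitted.

## §1. Finite coverings, fibrations, and zeros of closed 1-forms

The Novikov inequalities [N] are exact in dimensions $\ge6$ when the fundamental group is $\mathbf Z$ (Farber [F1]), and for generic classes when it is free abelian (Pajitnov [P1]). For other groups there are further obstructions. Farber [F2] obtained them from flat bundles, and showed that twisted homology at a number which is not a Dirichlet unit forces zeros. We ask how much of this survives when one is free to pass to a finite covering and to change the class.

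In dimension three nothing survives for hyperbolic manifolds, by the theorems of Agol [A1], [A2]. The same is conjectured in all odd dimensions [K2]. Fibered hyperbolic manifolds with cusps have been constructed in dimensions 5 and 7 [IMM], [G]. The results of Kielak [K1], Fisher [Fi] and Fisher, Italiano and Kielak [FIK], together with a recent theorem of Chen [C], prove a homological form of the conjecture over fields. Two difficulties remain: the passage from fields to the integers, and finite presentability of the kernel (see [C], Remark 1.4). We remove both for products. For a single manifold we show that the first costs only a bounded number of zeros.

**1.1.** Manifolds are smooth, closed and connected, and coverings are connected. For a Morse closed 1-form $\omega$ we denote by $c_j(\omega)$ the number of zeros of index $j$. A manifold *virtually fibers* if some finite covering is a smooth fiber bundle over the circle. Equivalently, some finite covering carries a closed 1-form without zeros.

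**1.2.** A group $G$ is *RFRS* if it has a chain of finite index normal subgroups $G=G_0\supset G_1\supset\cdots$ with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\mathbf Q)$. This property passes to subgroups.

Throughout, $F$ is one of the fields $\mathbf Q$, $\mathbf F_p$. For $G$ RFRS, the ring $FG$ has a canonical (Hughes-free) skew field of fractions $D_F(G)$, see [J]. If $\pi_1M=G$, put
$$\beta_j(M;F)=\dim_{D_F(G)}H_j(M;D_F(G)).$$
If $\pi_1M$ is only virtually RFRS, compute this number in a finite covering and divide by the degree. The numbers $\beta_j(M;\mathbf Q)$ are the usual $L^2$-Betti numbers.

We will use the following condition on $M$:

$(*)$ *$\pi_1M$ has a finite index subgroup which is RFRS and embeds in a CAT(0) group.*

It holds if $\pi_1M$ is virtually special, that is, virtually a subgroup of a right-angled Artin group [A1]. It also holds for hyperbolic manifolds with virtually RFRS fundamental group. These include all arithmetic hyperbolic manifolds of simplest type [HW], which exist in every dimension $\geq 2$. The embedding in $(*)$ serves only to make a Whitehead group vanish.

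**1.3. Theorem.** *Let $M_1$ and $M_2$ satisfy $(*)$, with $\dim M_1+\dim M_2\ge6$. Suppose that*
$$\beta_j(M_1;\mathbf F_p)=0,\qquad \beta_j(M_2;\mathbf Q)=0\tag{1-1}$$
*for all $j$ and all primes $p$. Then $M_1\times M_2$ virtually fibers.*

**1.4. Corollary.** *Let $M_1$ and $M_2$ be hyperbolic manifolds of odd dimensions $\ge 3$ with virtually RFRS fundamental groups, for instance arithmetic of simplest type. Then $M_1\times M_2$ virtually fibers.*

**1.5. Corollary.** *Let $M$ satisfy $(*)$, with $\dim M\ge3$. Then $M\times M$ virtually fibers if and only if $\beta_j(M;F)=0$ for all $j$ and all $F$.*

These statements are proved in §3.

**Remark 1.** The criterion of 1.5 is false for $M$ itself, see §6. Corollary 1.4 does not settle the virtual fibering conjecture for a single hyperbolic manifold, and we do not prove that conjecture here.

**Remark 2.** The mechanism is easily seen on line bundles. Let $z^\xi$ be the flat line bundle with monodromy $z^{\xi(g)}$, where $z\in\mathbf C^*$. By the Künneth formula,
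$$H_*(M_1\times M_2;z^{\xi_1+L\xi_2})=H_*(M_1;z^{\xi_1})\otimes H_*(M_2;(z^L)^{\xi_2}).$$
Suppose that each factor has nonzero homology at only finitely many points. If $z$ is not a Dirichlet unit, then $z^L$ leaves every finite set as $L\to\infty$. So for large $L$ the obstruction of [F2] disappears on the product. Lemma 3.1 is a version of this observation over the noncommutative Novikov ring. That a class on a product can behave better over $\mathbf Z$ than its components was found by Schütz [S3].

**1.6.** When zeros cannot be removed, one wants to count them. For $\pi_1M$ virtually RFRS put
$$e_j(F)=\sum_{i\le j}(-1)^{j-i}\beta_i(M;F),\qquad \gamma_j(M)=\max_F e_j(F)+\max_F e_{j-1}(F).\tag{1-2}$$
With $q_j=\max_Fe_j(F)-e_j(\mathbf Q)$ this takes Novikov's form, $\gamma_j=\beta_j(M;\mathbf Q)+q_j+q_{j-1}$.

**1.7. Theorem.** *Let $M$ have dimension $n\ge6$ and infinite, virtually RFRS fundamental group.*

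(a) *Every Morse closed 1-form $\omega$ on a covering of degree $d$ satisfies $c_j(\omega)\ge d\,\gamma_j(M)$ for all $j$.*

(b) *There are a constant $c$ and coverings of arbitrarily large degree $d$ with Morse forms $\omega$ such that*
$$c_j(\omega)\le d\,\gamma_j(M)+c\tag{1-3}$$
*for $4\le j\le n-4$.*

(c) *If a finite index subgroup of $\pi_1M$ maps onto $\mathbf Z$ with finitely presented kernel, then (1-3) can be achieved for all $j$ simultaneously.*

The proof occupies §4 and §5.

**Remark 3.** For hyperbolic $M$, Chen's theorem gives $\gamma_j=0$ for $j\ne n/2$ and $\gamma_{n/2}=|\chi(M)|$. Thus, outside the middle index, the numbers of zeros in (b) and (c) stay bounded while the volume tends to infinity.

**Remark 4.** The closest earlier result to 1.7 known to us is Pajitnov's computation [P3] of the asymptotic Morse numbers of cyclic coverings for $\pi_1=\mathbf Z^m$, which addresses a question of Gromov. The use of mod $p$ homology growth as an obstruction to virtual fibering is due to Avramidi, Okun and Schreve [AOS].

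## §2. Novikov acyclicity over fields

This section collects the algebra needed for both theorems. The arguments are known. In particular, Proposition 2.4 is essentially contained in [FIK].

**2.1.** Let $R$ be a commutative ring and $\xi:G\to\mathbf R$ a homomorphism. The Novikov ring $RG_\xi$ consists of the formal sums $\sum r_gg$ having finitely many nonzero terms in each set $\{\xi\le\text{const}\}$. For a matrix $A$ over this ring, let $v(A)$ be the least value of $\xi$ on the supports of its entries. Then $v(AB)\ge v(A)+v(B)$. If $A$ is square and $v(A)>0$, then $1-A$ is invertible.

A *complex* is a finite chain complex $C$ of finitely generated, free, based right $\mathbf ZG$-modules. We call $\xi$ *$R$-acyclic* for $C$ if $C\otimes RG_\xi$ is acyclic, or equivalently contractible.

**2.2. Lemma.**

(a) *$\xi$ is $R$-acyclic if and only if there is a map $h$ of degree one, with entries in $RG$, such that $v(1-\partial h-h\partial)>0$. In particular, the $R$-acyclic classes form an open cone.*

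(b) *$R$-acyclicity is preserved by restriction to a subgroup of finite index.*

(c) *A $\mathbf Q$-acyclic class is $\mathbf Z[1/N]$-acyclic for some $N$. For a $\mathbf Z[1/N]$-acyclic class there are a power $m$ of $N$ and a chain map $a:C\to C$ over $\mathbf ZG$ with*
$$a\simeq m\cdot 1,\qquad v(a)>0.\tag{2-1}$$

(d) *If $\xi$ is $\mathbf F_p$-acyclic for every prime $p$ dividing $m$, then it is $\mathbf Z/m$-acyclic, and there is a chain map $u$ of $C\otimes\mathbf ZG_\xi$ with*
$$1\simeq m\cdot u.\tag{2-2}$$

*Proof.* (a) Given a contraction $H$, keep finitely many of its terms, so that the resulting map $h$ satisfies $v(H-h)>-v(\partial)$. Then $1-\partial h-h\partial=\partial(H-h)+(H-h)\partial$ has $v>0$. Conversely, the inequality makes the null-homotopic chain map $\partial h+h\partial$ invertible. The inequality is a finite set of conditions $\xi(g)>0$.

(b) For $G'$ of finite index, $RG_\xi=RG\otimes_{RG'}RG'_\xi$.

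(c) The map $h$ of (a) has finitely many coefficients, so they lie in some $\mathbf Z[1/N]$. Choose a power $m$ of $N$ with $mh$ integral, and put $a=m(1-\partial h-h\partial)$.

(d) The module $(\mathbf Z/m)G_\xi$ has a finite filtration with quotients $\mathbf F_pG_\xi$, $p\mid m$. This gives the first claim. Lift a contraction, coefficient by coefficient, to a map $H$ over $\mathbf ZG_\xi$. Then $1-\partial H-H\partial=mu$ for some $u$. It is a chain map because $\mathbf ZG_\xi$ has no additive torsion. ∎

**2.3.** For a finitely generated RFRS group $G$ we quote the following facts.

(i) If $G'$ has index $d$ in $G$, restriction of scalars to $G'$ multiplies the rank of a matrix over $D_F$ by $d$. Hence the numbers $\beta_j$ and $\gamma_j$ are multiplicative in finite coverings [Fi].

(ii) If $\pi_1M=G$, then $\beta_j(M;F)\le\dim_FH_j(M;F)$. This follows from the universality of $D_F(G)$, see [J].

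(iii) Let $\eta:G\to\mathbf Z$ be onto, with kernel $K$ and $\eta(t)=1$. By Hughes-freeness, the inclusion $FG=FK[t^{\pm1}]\subset D_F(G)$ extends to an embedding of $D_F(G)$ in a skew Laurent series field $D((t))$, where $D\supset FK$ is a skew field.

(iv) (Kielak [K1], Theorem 5.2, for $\mathbf Q$; Fisher [Fi], Theorem 5.2, in general.) If $C\otimes D_F(G)$ is acyclic, there are a finite index subgroup $H$ and an open set $V=-V\subset H^1(H;\mathbf R)$ of $F$-acyclic classes whose closure contains the image of $H^1(G;\mathbf R)$.

Suppose that an open cone $U(H)\subset H^1(H;\mathbf R)\setminus\{0\}$ is given for each finite index subgroup $H$. We call this family *admissible* if $U(G)\neq\emptyset$ and restriction maps $U(H)$ into $U(H')$ whenever $H'\subset H$. If $G\ne1$, the nonzero classes form an admissible family.

**2.4. Proposition.** *Let $U$ be admissible. Suppose that $C\otimes D_F(G)$ is acyclic for all $F$ in a finite set $S$. Then there are a finite index subgroup $H$ and a primitive integral class $\psi\in U(H)$ such that $\psi$ and $-\psi$ are $F$-acyclic for all $F\in S$.*

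*Proof.* Apply (iv) to one field $F\in S$. The set $V$ meets $U(H)$, since $U(H)$ is open and contains a class restricted from $G$. Replace $G$ by $H$. Replace $U$ by its subfamily of classes $\psi$ for which $\pm\psi$ are $F$-acyclic. The new family is admissible by 2.2(a),(b), and the hypothesis on the other fields persists by (i). After all fields have been treated, choose a primitive integral class in the remaining open cone. ∎

## §3. Proof of Theorem 1.3

The proof combines (2-1) on one factor with (2-2) on the other.

**3.1. Lemma.** *For $i=1,2$ let $C^i$ be a complex over $\mathbf ZG_i$, and let $\xi_i:G_i\to\mathbf R$. Suppose that $\xi_2$ is $\mathbf Z[1/N]$-acyclic, and that $\xi_1$ is $\mathbf F_p$-acyclic for all $p\mid N$. Then for all sufficiently large $L$ the class $\xi=\xi_1+L\xi_2$ on $G_1\times G_2$ is $\mathbf Z$-acyclic for $C^1\otimes_{\mathbf Z}C^2$.*

*Proof.* By 2.2(c) there are a power $m$ of $N$ and a chain map $a\simeq m$ of $C^2$, defined over $\mathbf ZG_2$, with $v_{\xi_2}(a)>0$. By 2.2(d) we have $1\simeq mu$ on $C^1\otimes\mathbf Z(G_1)_{\xi_1}$. Neither $a$ nor $u$ depends on $L$.

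The ring $\Lambda=\mathbf Z(G_1\times G_2)_\xi$ contains $\mathbf Z(G_1)_{\xi_1}$ and $\mathbf ZG_2$ as commuting subrings. Hence $u$, $a$ and both homotopies act on $(C^1\otimes C^2)\otimes\Lambda$, and there
$$1\ \simeq\ mu\otimes1\ =\ u\otimes m\ \simeq\ u\otimes a.\tag{3-1}$$
Moreover,
$$v_\xi(u\otimes a)\ \ge\ v_{\xi_1}(u)+L\,v_{\xi_2}(a),$$
which is positive for large $L$. The chain map $1-u\otimes a$ is then both invertible and null-homotopic. So the complex is contractible. ∎

**3.2.** We need four known theorems. Let $X$ be a manifold, $G=\pi_1X$, and $\xi:G\to\mathbf Z$ onto. Acyclicity refers to the chain complex of the universal covering.

(i) If $\pm\xi$ are $\mathbf Q$-acyclic, then $\ker\xi$ is finitely generated (Sikorav; see [K1], §3).

(ii) The fiber product of two epimorphisms from finitely presented groups onto $\mathbf Z$ is finitely presented, provided that one of the two kernels is finitely generated. This is a case of the asymmetric 1-2-3 theorem [BHMS].

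(iii) A torsion-free subgroup of a product of CAT(0) groups has trivial Whitehead group [BL].

(iv) Suppose that $\ker\xi$ is finitely presented and that $\pm\xi$ are $\mathbf Z$-acyclic. Then the infinite cyclic covering of $X$ is finitely dominated [R], [S2]. If in addition $\dim X\ge6$ and $\operatorname{Wh}(G)=0$, then $\xi$ is represented by a smooth fibration $X\to S^1$ (Farrell [Fr]).

**3.3. Proof of Theorem 1.3.** Passing to coverings, we may assume that each $G_i=\pi_1M_i$ is RFRS and embeds in a CAT(0) group. The groups $G_i$ are nontrivial, since $\beta_0=0$.

Apply 2.4 to $M_2$ with $S=\{\mathbf Q\}$. After replacing $M_2$ by a finite covering we obtain a primitive class $\psi_2$ such that $\pm\psi_2$ are $\mathbf Q$-acyclic. By 2.2(c) both are $\mathbf Z[1/N]$-acyclic for some $N$.

Now apply 2.4 to $M_1$ with $S=\{\mathbf F_p: p\mid N\}$. After replacing $M_1$ by a finite covering we obtain a primitive class $\psi_1$ such that $\pm\psi_1$ are $\mathbf F_p$-acyclic for all $p\mid N$.

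By Lemma 3.1, applied to both signs, there is an integer $L>0$ such that $\pm\psi$ are $\mathbf Z$-acyclic on $M_1\times M_2$, where $\psi=\psi_1+L\psi_2$. The class $\psi$ is primitive. Its kernel is the fiber product of the epimorphisms
$$\psi_1/L:\ \psi_1^{-1}(L\mathbf Z)\to\mathbf Z,\qquad -\psi_2:\ G_2\to\mathbf Z.$$
By 3.2(i), $\ker\psi_2$ is finitely generated. So $\ker\psi$ is finitely presented by 3.2(ii). RFRS groups are torsion-free, so $\operatorname{Wh}(G_1\times G_2)=0$ by 3.2(iii). Finally, 3.2(iv) gives a fibration in the class $\psi$. ∎

**3.4. Proof of the corollaries.** Chen's theorem ([C], Theorem 1.1) states that a hyperbolic $n$-manifold with virtually RFRS fundamental group has $\beta_j(M;F)=0$ for all $F$ and all $j\ne n/2$. With Theorem 1.3 this gives 1.4. The "if" part of 1.5 is the case $M_1=M_2$ of the theorem.

Conversely, suppose that $M\times M$ virtually fibers. A finite index subgroup of $\pi_1M\times\pi_1M$ contains the square of a finite index subgroup of $\pi_1M$. We may therefore assume that $\pi_1M$ is RFRS and that $M\times M$ itself fibers, with primitive class $(\xi_1,\xi_2)$ and fiber $V$. Let $V$ have a triangulation with $k$ simplices.

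Fix $d$. Let $M^{(i)}$ be the covering of $M$ defined by the kernel of $\xi_i$ mod $d$, and let $d_i$ be its degree. The product $M^{(1)}\times M^{(2)}$ covers the $d$-fold cyclic covering of $M\times M$. So it fibers over the circle, and its fiber covers $V$ with degree $d_1d_2/d$. Its total Betti number over $F$ is thus at most $2k\,d_1d_2/d$.

By the Künneth formula and 2.3(i),(ii), the same number is at least $d_1d_2\big(\sum_j\beta_j(M;F)\big)^2$. Letting $d\to\infty$ gives $\beta_j(M;F)=0$. ∎

## §4. Cancellation in cyclic coverings

Here we prepare the proof of Theorem 1.7. We first find a square block of a boundary matrix which is invertible over all the skew fields at once. We then show that such a block cancels almost completely in cyclic coverings.

In 4.1 and 4.2, $G$ is a nontrivial finitely generated RFRS group. We fix $\eta$ and $t$ as in 2.3(iii), and $v$ denotes the order in $t$ on $D((t))$.

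**4.1. Lemma.** *Let $P$ be an $m\times m$ matrix over $FG$, supported in $\{|\eta|\le w\}$ and invertible over $D_F(G)$. Then $v(P^{-1})\ge-2mw$.*

*Proof.* The matrix $Q=t^wP$ has entries in $D[t]$ of degree at most $2w$. It maps the vectors of degree $<k$ injectively into those of degree $<k+2w$. So its cokernel on $D[t]^m$ has dimension at most $2mw$ over $D$.

Put $O=D[[t]]$. The submodules $QO^m+t^kO^m$ of $O^m$ decrease with $k$, and each has codimension at most $2mw$. Two consecutive ones therefore coincide for some $k\le2mw$. By Nakayama's lemma, $t^kO^m\subset QO^m$. Hence $v(Q^{-1})\ge-2mw$, and the claim follows. ∎

This bound does not depend on $F$. That allows a form of Kronecker's substitution which works for all fields simultaneously.

**4.2. Lemma.** *Let $A$ be an $r\times s$ matrix over $\mathbf ZG$ having rank at least $\rho$ over every $D_F(G)$. After elementary row and column operations over $\mathbf ZG$, the upper left $\rho\times\rho$ block of $A$ is invertible over every $D_F(G)$.*

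*Proof.* Suppose that the upper left $m\times m$ block $P$ has this property, with $0\le m<\rho$. Let $A$ be supported in $\{|\eta|\le w\}$. For each $F$, consider the Schur complement
$$T=A_{22}-A_{21}P^{-1}A_{12}$$
over $D_F(G)$. It is nonzero, since $m<\rho$.

By 4.1, $v(T_{ik})\ge-2(m+1)w$. If $T_{ik}\ne0$, the corresponding bordered $(m+1)\times(m+1)$ submatrix of $A$ is invertible, and $T_{ik}^{-1}$ is an entry of its inverse. Applying 4.1 again gives
$$|v(T_{ik})|\le2(m+1)w\quad\text{whenever }T_{ik}\ne0.\tag{4-1}$$

Number the rows and columns of $A$ outside $P$ by $i,k=0,1,\dots$, and fix $L>4(m+1)w$. To row $0$ add each row $i>0$, multiplied on the left by $t^{Li}$. To column $0$ add each column $k>0$, multiplied on the right by $t^{Lrk}$. This leaves $P$ unchanged and replaces $T_{00}$ by
$$\sum_{i,k}t^{Li}\,T_{ik}\,t^{Lrk}.$$
The numbers $i+rk$ are distinct. By (4-1), the nonzero terms of this sum have distinct orders. So the sum is nonzero for every $F$, and the upper left block of size $m+1$ is invertible. ∎

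In the next lemma the group is arbitrary. We regard a square matrix as a complex with two terms.

**4.3. Lemma.** *Let $\psi:H\to\mathbf Z$ be onto, and let $H_d=\psi^{-1}(d\mathbf Z)$. Let $B$ be a $\rho\times\rho$ matrix over $\mathbf ZH$, supported in $\{|\psi|\le w\}$. Suppose that $\psi$ is $\mathbf Z[1/N]$-acyclic for $B$, and $\mathbf F_p$-acyclic for all $p\mid N$. Then for $d>2w+1$ the matrix of $B$ over $\mathbf ZH_d$ contains, after elementary column operations, a unitriangular submatrix of size $\rho(d-2w-1)$.*

*Proof.* Let $\psi(t)=1$ and $K=\ker\psi$. Write $E=(\mathbf ZH)^\rho=\bigoplus_{i\in\mathbf Z}E_i$, where $E_i$ consists of the vectors supported in $\psi^{-1}(i)$. Each $E_i$ is a free right $\mathbf ZK$-module with basis $e_\alpha t^i$, $1\le\alpha\le\rho$. We have $BE_i\subset E_{[i-w,\,i+w]}$.

We claim that for each $k\ge w$ the composition of $B$ with the projection,
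$$E_{[0,\,k+w]}\longrightarrow E_{[w,\,k]},\tag{4-2}$$
is onto. Its cokernel is $Z=E/(BE+E_{<w}+E_{>k})$. Let $Z_i$ be the image of $E_{\ge i}$ in $Z$, so that $Z_w=Z$ and $Z_{k+1}=0$.

By 2.2(c) there are a power $m$ of $N$ and integral matrices $h,a$ with $Bh=m-a$ and $v(a)>0$. Hence $mZ_i\subset Z_{i+1}$, and a power of $m$ annihilates $Z$.

By 2.2(d) and 2.2(a) there are integral matrices $h',b$ with $Bh'\equiv1-b \pmod m$ and $v(b)>0$. Hence $Z_i\subset mZ+Z_{i+1}$, and so $Z=mZ$. Together these give $Z=0$, proving the claim.

Over $\mathbf ZH_d$ the module $E$ has the basis $e_\alpha t^i$, $0\le i<d$. For a vector in $BE_{[0,d-1]}$, the coordinate at $e_\alpha t^k$ with $w\le k\le d-w-1$ equals its coordinate over $\mathbf ZK$. Indeed, no other level congruent to $k$ mod $d$ occurs in such a vector.

For each $\alpha$ and each $k$ with $w\le k\le d-w-2$, choose $s_{\alpha,k}\in E_{[0,k+w]}$ which is mapped by (4-2) to $e_\alpha t^k$. In the source of $B$, replace the basis vector $e_\alpha t^{k+w+1}$ by
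$$y_{\alpha,k}=e_\alpha t^{k+w+1}+s_{\alpha,k}.$$
This change of basis is unitriangular. Since $BE_{k+w+1}\subset E_{>k}$, the projection of $By_{\alpha,k}$ to $E_{[w,k]}$ is $e_\alpha t^k$. So the submatrix with columns $y_{\alpha,k}$ and rows $e_\alpha t^k$, $w\le k\le d-w-2$, is unitriangular. ∎

## §5. Proof of Theorem 1.7

By multiplicativity we may replace $M$ by any finite covering. We assume that $G=\pi_1M$ is RFRS.

**5.1. Part (a).** It suffices to treat a form $\omega$ on $M$ itself. We show that for every $F$
$$\sum_{i\le j}(-1)^{j-i}c_i(\omega)\ \ge\ e_j(F).\tag{5-1}$$
If $\omega$ is exact, this is the Morse inequality over the skew field $D_F(G)$.

Otherwise, add to $\omega$ a small closed form vanishing near its zeros, and rescale. This makes the class primitive integral without changing the zeros. Cutting along a regular level shows that the $d$-fold cyclic covering is homotopy equivalent to a cell complex with $d\,c_i(\omega)+O(1)$ cells of dimension $i$. Apply the Morse inequalities over $D_F$ to this covering, divide by $d$, and let $d\to\infty$. This gives (5-1).

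Now add (5-1) for $j$ and for $j-1$, choosing the two fields independently. The result is $c_j(\omega)\ge\gamma_j(M)$.

**5.2. Choice of blocks.** Let $C$ be the complex of a handle decomposition of $M$, and let $r_j$ be the rank of $C_j$. Let $\rho_j$ be the minimum over $F$ of the rank of $\partial_j:C_j\to C_{j-1}$ over $D_F(G)$. The Euler–Poincaré formula turns (1-2) into
$$\gamma_j(M)=r_j-\rho_j-\rho_{j+1}.\tag{5-2}$$

For part (b) let $j$ run over $4\le j\le n-3$. For part (c) let it run over all degrees. We make elementary changes of bases so that $\partial_j$ contains a $\rho_j\times\rho_j$ block $B_j$ which is invertible over every $D_F(G)$. We also arrange that its set of columns $J_j$ is disjoint from the set of rows $I_{j+1}$ of $B_{j+1}$. Both are subsets of the basis of $C_j$.

Proceed by increasing $j$, starting with Lemma 4.2. Suppose that $B_j$ has been found. Over each $D_F(G)$, the map $\partial_j$ is injective on the span of $J_j$, so this span meets the image of $\partial_{j+1}$ only in zero. Deleting the rows $J_j$ from $\partial_{j+1}$ therefore does not change its rank. Apply 4.2 to the remaining rows. The operations used change only the basis of $C_{j+1}$ and the basis vectors of $C_j$ outside $J_j$. They do not affect the earlier blocks.

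**5.3. Choice of the class.** For part (b), let $U(H)$ consist of all nonzero classes.

For part (c), we may assume that $G$ itself maps onto $\mathbf Z$ with finitely presented kernel. Let $U(H)$ consist of the classes $\psi$ with $\pm\psi$ in the homotopical invariant $\Sigma^2(H)$. This set is open and is preserved by restriction to finite index subgroups. An integral class lies in it exactly when its kernel is finitely presented [Re]. So $U$ is admissible.

Put $B=\bigoplus B_j$. Apply 2.4 to $B$ with $S=\{\mathbf Q\}$. By 2.2(c), the resulting class is $\mathbf Z[1/N]$-acyclic for some $N$. Intersect $U$ with the $\mathbf Z[1/N]$-acyclic classes, and apply 2.4 again with $S=\{\mathbf F_p:p\mid N\}$.

We obtain a finite index subgroup $H$ and a primitive class $\psi\in U(H)$ for which each $B_j$ satisfies the hypotheses of 4.3. Replace $M$ by the corresponding covering. This multiplies $r_j$, $\rho_j$ and $\gamma_j$ by its degree.

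**5.4. Cancellation.** Let $M_d$ be the $d$-fold cyclic covering defined by $\psi$. Lemma 4.3 produces in each $\partial_j$ a unitriangular block of size $\rho_j(d-2w-1)$, where $w$ is independent of $d$. The change of basis takes place inside the span of the lifts of $J_j$. So it does not alter the rows of $\partial_{j+1}$ lying over $I_{j+1}$.

Gaussian elimination of a unitriangular block of $\partial_j$ is a simple homotopy equivalence. It removes the generators indexing the columns and rows of the block. In $\partial_{j+1}$ and $\partial_{j-1}$ it merely deletes the corresponding rows and columns. Since $J_j\cap I_{j+1}=\emptyset$, the other blocks are unaffected, and all of them can be eliminated in turn.

By (5-2), when the blocks in both $\partial_j$ and $\partial_{j+1}$ have been eliminated, the number of generators left in degree $j$ is
$$d\,\gamma_j(M)+(2w+1)(\rho_j+\rho_{j+1}).\tag{5-3}$$

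For part (b), all the operations involve handles of indices between $3$ and $n-3$. In this range elementary changes of basis are realized by handle slides, and algebraic cancellations by the Whitney trick ([L], Chapter 1). We obtain a Morse function on $M_d$ having (5-3) critical points of index $j$ for $4\le j\le n-4$. Its differential proves (b).

**5.5. Part (c).** We use two results of Schütz [S1]; for integral classes see also Pajitnov [P2]. Let $X$ be a manifold of dimension $n\ge6$, and let $\xi$ be an integral class with finitely presented kernel. Let $\Lambda$ be its Novikov ring over $\mathbf Z$.

(i) The class $\xi$ contains a Morse form without zeros of indices $0,1,n-1,n$.

(ii) Let $P$ be a finite based free $\Lambda$-complex, concentrated in degrees $2,\dots,n-2$ and simple homotopy equivalent to $C_*(\tilde X)\otimes\Lambda$. Then $\xi$ contains a Morse form with $c_j=\operatorname{rank}P_j$ for all $j$.

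By (i) and part (a), $\gamma_j(M)=0$ for $j=0,1,n-1,n$. Take $X=M_d$ and $\xi=\psi/d$, whose kernel is $\ker\psi$. Let $P$ be the complex obtained in 5.4, tensored with $\Lambda$. By (5-3), its ranks in these four degrees are bounded independently of $d$. By (i), its homology vanishes in degrees $0,1$, and its cohomology vanishes in degrees $n-1,n$.

The usual folding of a chain complex now applies. It trades the generators of degree $0$ for as many of degree $2$, and then those of degree $1$ for as many of degree $3$. Dually, it trades those of degrees $n$ and $n-1$ for generators of degrees $n-2$ and $n-3$. These are simple equivalences, and they change each rank by a bounded amount. Statement (ii) then gives a Morse form on $M_d$ satisfying (1-3) for all $j$. ∎

## §6. An example

We exhibit a manifold which has no fibered finite covering, although all the numbers $\beta_j(M;F)$ vanish.

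**6.1.** Attach a 3-cell to $S^1\vee S^2$ along the element $2t-3$ of $\pi_2=\mathbf Z[t^{\pm1}]$, and call the result $Y$. Let $W$ be a smooth regular neighborhood of $Y$ in $\mathbf R^{n+1}$, with $n\ge7$, and put $M=\partial W$. The pair $(W,M)$ is $(n-3)$-connected. So $\pi_1M=\mathbf Z$, and $M$ has the same twisted homology as $Y$ in degree 2.

Here $D_F(\mathbf Z)=F(t)$. The polynomials $t-1$ and $2t-3$ are nonzero over every field, so $H_*(W;F(t))=0$. By Lefschetz duality, $H_*(W,M;F(t))=0$ as well. Thus $\beta_j(M;F)=0$ and $\gamma_j(M)=0$ for all $j$ and $F$.

**6.2.** For a suitable generator $\xi$ of $H^1(M;\mathbf Z)$ we have $H_2(M;z^\xi)\ne0$ at $z=3/2$. Every finite covering of $M$ is a cyclic covering $M_d$. The bundle $z^\xi$ pulls back to $(z^d)^{\xi_d}$, where $\xi_d$ generates $H^1(M_d;\mathbf Z)$. By transfer, its homology in degree 2 is still nonzero.

The number $(3/2)^d$ is not a Dirichlet unit. By [F2], Theorem 1.3, every Morse form in the class $\xi_d$ has a zero of index 2. Every nonzero real class on $M_d$ is a multiple of $\xi_d$, so $M$ does not virtually fiber.

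Hence the constant $c$ in Theorem 1.7(c) cannot be taken to be zero. On the other hand, $M\times M$ virtually fibers by Corollary 1.5.
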